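\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The number of smooth toric Fano $d$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(d)$ be the number of isomorphism classes of smooth toric Fano varieties of dimension $d$. Kreuzer and Nill showed that $N(5)=866$, and $N(d)$ is now known for $d\le 9$. We prove that
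\[(1-o(1))\,d\log d\le \log N(d)\le O(d\log^{19}d).\]
The lower bound shows that the exponential upper bound asked for by Moraga does not exist. We also show that the classification in dimension $d$ can be computed in time $\exp(O(d\log^{19}d))$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{smooth Fano $d$-polytope} is a lattice polytope in $\R^d$ with the origin in its interior, such that the vertices of every facet form a basis of $\Z^d$. Up to $GL_d(\Z)$, these polytopes correspond bijectively to the isomorphism classes of smooth complex toric Fano $d$-folds \cite{Bat99}. Let $N(d)$ be the number of classes. Logarithms are natural.

\subsection*{Previous results}
The known values are
\[
\begin{array}{c|ccccccccc}
d&1&2&3&4&5&6&7&8&9\\ \hline
N(d)&1&5&18&124&866&7622&72256&749892&8229721
\end{array}
\]
Dimension $3$ is due to Batyrev \cite{Bat81} and Watanabe--Watanabe \cite{WW}, and dimension $4$ to Batyrev \cite{Bat99} and Sato \cite{Sato}. The value $N(5)=866$ is the main theorem of Kreuzer and Nill \cite{KN}. {\O}bro \cite{Obro} gave an algorithm for every $d$ and used it up to $d=8$. Lorenz and Paffenholz \cite{LP} reached $d=9$. In arbitrary dimension only special families have been classified, such as polytopes with at least $3d-2$ vertices \cite{AJP} and Fano Bott manifolds \cite{CLMP}.

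Much less was known about the growth of $N(d)$. In a 2026 survey, Moraga \cite[\S2]{Mor} records the asymptotic lower bound $5.86^d$, obtained from products, and notes that no exponential upper bound is known. His Problem~2.2 asks for constants with $c_1^d<N(d)<c_2^d$. The best upper bound I know of is $\exp(O(d^2))$, which follows from {\O}bro's coordinate inequalities (see Remark~\ref{rem:old}). So $\log N(d)$ was known only to lie between the orders $d$ and $d^2$.

\subsection*{New results}
We determine $\log N(d)$ in all dimensions up to a power of $\log d$.

\begin{main}\label{thm:A}
There is an absolute constant $C$ such that for all $d\ge3$,
\[
d\log d-2d\log\log d-Cd\ \le\ \log N(d)\ \le\ C\,d\log^{19}d .
\]
In particular $N(d)=\exp(d^{1+o(1)})$, while $N(d)^{1/d}\to\infty$.
\end{main}

Thus the constant $c_2$ in Moraga's problem does not exist. The proof of the upper bound also gives a classification algorithm.

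\begin{main}\label{thm:B}
There is a deterministic algorithm that, given $d\ge3$, lists the smooth Fano $d$-polytopes up to isomorphism in time $\exp(O(d\log^{19}d))$.
\end{main}

By Theorem~\ref{thm:A}, this time is $N(d)^{O(\log^{18}d)}$, which is quasi-polynomial in the length of the output. Both results are asymptotic. They give no new exact value of $N(d)$, and the exponent $19$ has not been optimized.

\subsection*{Tools}
Besides textbook facts, we use two published theorems.

\begin{theorem}[Casagrande \cite{Cas}]\label{thm:cas}
A smooth Fano $d$-polytope has at most $3d$ vertices.
\end{theorem}

\begin{theorem}[Regev and Stephens-Davidowitz {\cite[Theorem 1.2]{RSD}}]\label{thm:RM}
Let $\Lambda$ be a Euclidean lattice of rank $k\ge 1$ all of whose sublattices have determinant at least $1$. Put $t=10(\log k+2)$. Then $\sum_{x\in\Lambda}e^{-\pi t^2\|x\|^2}\le 3/2$. In particular, $\Lambda$ has at most $\frac32e^{\pi t^2r^2}$ points of norm at most $r$.
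\end{theorem}

\subsection*{Outline}
Section~\ref{sec:lower} proves the lower bound by an explicit construction. For the upper bound we encode the Gale dual vectors $D_1,\dots,D_n$ of a polytope with $n$ vertices. Smoothness implies that every linear functional can be changed by an integral one so that it is less than $1$ on every $D_j$ and nonnegative on their sum (Section~\ref{sec:gale}). This produces many sparse functionals that are small on most of the vectors not yet encoded.

Up to logarithmic factors, a sample of $\beta$ of those vectors identifies the $\beta$-sparse functionals with this property. The functionals in turn confine most of the vectors to a list of size $\exp(n/\beta)$ (Sections~\ref{sec:lattice} and~\ref{sec:list}). Using this list, a sample of size $2\beta$ can be written down with about $n$ bits, and we repeat (Section~\ref{sec:code}). Section~\ref{sec:alg} makes the encoding effective.

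\section{The lower bound}\label{sec:lower}

Let $T\ge k\ge2$, $m\ge1$ and $d=T+mk$. Take a basis of $\Z^d$ consisting of vectors $f_t$ $(1\le t\le T)$ and $g_{ij}$ $(1\le i\le m,\ 1\le j\le k)$. Given $k$-element subsets $H_1,\dots,H_m$ of $\{1,\dots,T\}$, define $g_{i0}$ by
\begin{equation}\label{eq:rel}
g_{i0}+g_{i1}+\dots+g_{ik}=\sum_{t\in H_i}f_t .
\end{equation}
Let $P_H$ be the convex hull of all $\pm f_t$ and all $g_{ij}$ with $0\le j\le k$. The associated variety is a $(\mathbb P^1)^T$-bundle over $(\mathbb P^k)^m$. It is a generalized Bott manifold, and Suyama \cite{Suy} gave a Fano criterion for these. We check what we need directly.

\begin{lemma}
The polytope $P_H$ is a smooth Fano $d$-polytope. Each isomorphism class arises from at most $m!\,T!$ tuples $(H_1,\dots,H_m)$.
\end{lemma}

\begin{proof}
Choose one of $\pm f_t$ for each $t$, and all but one of $g_{i0},\dots,g_{ik}$ for each $i$. By \eqref{eq:rel}, the chosen vectors form a lattice basis. Let $\varphi$ be the linear form equal to $1$ on them. It equals $-1$ on each omitted $\pm f_t$. On the omitted $g_{ij}$ it equals $\sum_{t\in H_i}\varphi(f_t)-k\le0$. So the chosen vectors are the vertices of a facet.

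The cones over these facets cover $\R^d$. Indeed, modulo the span of the $f_t$ they give the fan of $(\mathbb P^k)^m$, and that span is covered by orthants. Hence the origin is interior and there are no other facets.

The minimal non-faces of $P_H$ are therefore the pairs $\{\pm f_t\}$ and the blocks $\{g_{i0},\dots,g_{ik}\}$, and the blocks have size at least $3$. An isomorphism matches pairs with pairs and blocks with blocks. By \eqref{eq:rel}, $t\in H_i$ if and only if the sum of block $i$ has a nonzero component along pair $t$. So the isomorphism class determines the tuple up to permutations of the indices $i$ and $t$.
\end{proof}

For large $d$ put $k=\lceil\log d\rceil$, $m=\lfloor d/k-d/k^2\rfloor$ and $T=d-mk$. Then $d/k\le T<d/k+k$ and $\binom Tk\ge(d/k^2)^k$. Hence
\[
\log N(d)\ge (d-T)\log(d/k^2)-(m+T)\log d=d\log d-2d\log\log d-O(d).
\]
This is the lower bound in Theorem~\ref{thm:A}.

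\section{Gale duals}\label{sec:gale}

From now on $1\le\rho<n$, and $n$ exceeds a sufficiently large absolute constant. Implied constants are absolute. We write $\{t\}$ for the fractional part of a real number $t$, and $t_+=\max(t,0)$. Put
\[
\lambda=\lceil\log n\rceil,\qquad M=60\lambda^2,\qquad \Theta=2000\lambda^2,\qquad
\Omega=\{\xi\in\Z^\rho:\|\xi\|_1\le n^2\}.
\]
We often use $n^{1/\lambda}\le e$.

\begin{definition}
A tuple $(D_1,\dots,D_n)$ of vectors in $\Z^\rho$, with sum $b$, is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] The vectors $D_1,\dots,D_\rho$ are the standard basis, every $D_j$ lies in $\Omega$, $b\ge0$, and $\|b\|_1\le n$.
\item[(A2)] If $x\in\R^n_{\ge0}$ and $\sum_jx_jD_j=b$, then $\sum_j\min(x_j,1)\ge\rho$.
\item[(A3)] For every $y\in\R^\rho$ there is $u\in y+\Z^\rho$ with $\ip u{D_j}<1$ for all $j$ and $\ip ub\ge0$.
\end{enumerate}
\end{definition}

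Let $P$ be a smooth Fano $d$-polytope with vertices $v_1,\dots,v_n$, and put $\rho=n-d$. Choose a facet $F$ whose cone contains $\sum_jv_j$. This is a \emph{special facet} in the sense of {\O}bro \cite{Obro}; closely related choices appear in \cite{Cas,KN}. Number the vertices so that those of $F$ are $v_{\rho+1},\dots,v_n$, and write
\begin{equation}\label{eq:gale}
v_i=-\sum_{j>\rho}D_{ij}v_j\qquad(1\le i\le\rho).
\end{equation}
Put $D_j=(D_{1j},\dots,D_{\rho j})$ for $j>\rho$, and let $D_1,\dots,D_\rho$ be the standard basis. This tuple determines $P$ up to isomorphism. The real linear relations among the $v_j$ are exactly the vectors $(\ip u{D_j})_{j=1}^n$ with $u\in\R^\rho$. Such a relation is integral if and only if $u\in\Z^\rho$.

\begin{lemma}\label{lem:adm}
This tuple is admissible.
\end{lemma}

\begin{proof}
For a facet $F'$, let $\varphi_{F'}$ be the integral linear form equal to $1$ on $F'$. It is at most $0$ on the vertices outside $F'$.

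(A1) This is essentially in \cite{Obro}. We have $b_i=1-\varphi_F(v_i)\ge1$ and $\sum_ib_i=n-\varphi_F(\sum_jv_j)\le n$. For $j>\rho$, let $F'$ be the facet adjacent to $F$ that omits $v_j$, and put $t=1-\varphi_{F'}(v_j)\ge1$. Then
\[1\ge\varphi_{F'}(v_i)=1-b_i+tD_{ij},\]
so $D_{ij}\le b_i$. Thus the $i$th coordinates of $D_1,\dots,D_n$ are at most $b_i$ and sum to $b_i$. They are therefore at least $-nb_i$, and $\|D_j\|_1\le n\|b\|_1\le n^2$.

(A2) The vector $(1-x_j)_j$ is orthogonal to all relations. Hence $x_j=1-\varphi(v_j)$ for a linear form $\varphi$. Since $\varphi\le1$ on $P$, it is a convex combination of the forms $\varphi_{F'}$. For $\varphi=\varphi_{F'}$ the vector $x$ is integral with exactly $\rho$ nonzero entries, so $\sum_j\min(x_j,1)=\rho$. The general case follows by concavity.

(A3) Put $y_j=\ip y{D_j}$. The point $g=\sum_j\{y_j\}v_j=-\sum_j\lfloor y_j\rfloor v_j$ is integral and lies in the cone over some facet $F'$. By smoothness, $g=\sum_jz_jv_j$ with integers $z_j\ge0$ that vanish for $v_j\notin F'$. Moreover $\sum_jz_j=\varphi_{F'}(g)\le\sum_j\{y_j\}$. The relation $(\{y_j\}-z_j)_j$ corresponds to the required $u$.
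\end{proof}

\begin{remark}\label{rem:old}
Given $b$, the $d$ nonnegative integers $b_i-D_{ij}$ $(j>\rho)$ have sum at most $db_i$. So there are at most $2^{d(b_i+1)}$ choices for row $i$. With $n\le3d$, this gives the bound $N(d)\le\exp(O(d^2))$ mentioned in the introduction.
\end{remark}

Since $d<n\le3d$ by Theorem~\ref{thm:cas}, the upper bound in Theorem~\ref{thm:A} follows from the next result.

\begin{theorem}\label{thm:count}
For given $n$ and $\rho$, there are at most $\exp(O(n\lambda^{19}))$ admissible tuples.
\end{theorem}

\section{A lattice lemma}\label{sec:lattice}

The next lemma says that if the functionals that are usually small on a random lattice point fill a large volume, then that point concentrates on a proper affine subspace.

\begin{lemma}\label{lem:atom}
Let $1\le k\le n$, $H\ge1$ and $0<\alpha\le1$, with $H/\alpha\le\sqrt n$. Let $\mu$ be a finitely supported probability measure on $\Z^k$ whose support spans $\R^k$. Let $U\subset\R^k$ be measurable with $\vol U\ge\alpha^k$. Suppose that every $u\in U$ satisfies
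\[
|\ip u\xi|\le n^4\ \text{ on the support of }\mu,\qquad \mu\{\xi:|\ip u\xi|>H\}\le1/\lambda .
\]
Then some affine subspace of codimension at least $k/(5\lambda)$ has $\mu$-measure at least
$\exp(-O(\lambda^2H^2/\alpha^2))$.
\end{lemma}

\begin{proof}
The hypotheses imply that $U$ is bounded. Fix a basis $\zeta_1,\dots,\zeta_k$ of $\R^k$ in the support of $\mu$. Draw $\xi_1,\dots,\xi_{8k}$ independently from $\mu$, and put
\[
Q=\sum_{l=1}^{8k}\xi_l\xi_l^{\top}+n^{-8}\sum_{i=1}^k\zeta_i\zeta_i^{\top},\qquad
q(\xi)=\xi^{\top}Q^{-1}\xi .
\]

\emph{Step 1: choosing the sample.} We use the leave-one-out argument for leverage scores (cf.\ \cite{CLM}). Draw one more sample $\xi_0$, and put $Q_+=Q+\xi_0\xi_0^\top$. The $8k+1$ numbers $\xi_l^\top Q_+^{-1}\xi_l$ are identically distributed, and their sum is at most $\operatorname{tr}(Q_+^{-1}Q_+)=k$. Also $\xi_0^\top Q_+^{-1}\xi_0=q(\xi_0)/(1+q(\xi_0))$. Hence
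\[\mathbb E\,\mu\{q>1\}\le \frac{2k}{8k+1}<\frac14.\]
Let $X(u)$ be the number of $l\in\{1,\dots,8k\}$ with $|\ip u{\xi_l}|>H$. The average of $X$ over $U$ has expectation at most $8k/\lambda$. By Markov's inequality, we can fix a sample for which $\mu\{q\le1\}\ge\frac12$ and this average is at most $16k/\lambda$. Then $U'=\{u\in U:X(u)\le32k/\lambda\}$ has volume at least $\alpha^k/2$.

\emph{Step 2: the determinant of $Q$.} Take any $k$ of the $9k$ vectors $\xi_l$ and $n^{-4}\zeta_i$, and let $\delta$ be their determinant. Pairing with these vectors maps $U'$ into a union of at most $2^k$ boxes, each of volume at most
\[(2H)^k(n^4)^{32k/\lambda}\le(2e^{128}H)^k.\]
Hence $|\delta|\le(8e^{128}H/\alpha)^k$. By the Cauchy--Binet formula,
\[
(\det Q)^{1/2}\le\Gamma^k,\qquad\text{where }\Gamma=2^8e^{128}H/\alpha .
\]
Since $n$ is large, $e\Gamma\le n$.

\emph{Step 3: passing to a quotient.} Give $\R^k$ the Euclidean norm $\|\xi\|=e\Gamma\,q(\xi)^{1/2}$. In this norm $\det\Z^k\ge e^k$ and $\|\zeta_i\|\le e\Gamma n^4\le n^5$. The ball of radius $e\Gamma$ has $\mu$-measure at least $\frac12$.

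As in the theory of the canonical filtration \cite{Gra}, choose a sublattice $\Lambda_0\subseteq\Z^k$ of least determinant among all ranks, where the zero lattice has determinant $1$. It is primitive. Let $\Lambda=\Z^k/\Lambda_0$, realized by orthogonal projection, and let $c$ be its rank. By minimality, every sublattice of $\Lambda$ has determinant at least $1$, and $\det\Lambda\ge e^k$.

The images of the $\zeta_i$ include $c$ independent vectors of $\Lambda$, so $\det\Lambda\le n^{5c}$. Thus $c\ge k/(5\lambda)$. By Theorem~\ref{thm:RM}, $\Lambda$ has at most $\exp(O(\lambda^2\Gamma^2))$ points of norm at most $e\Gamma$. The fibres over these points are affine subspaces of codimension $c$, and together they have measure at least $\frac12$. One of them is as required.
\end{proof}

\section{Short lists}\label{sec:list}

In this section fix the following data:
\begin{itemize}
\item a basis $(D_i)_{i\in B}$ of $\R^\rho$ consisting of integer vectors, not necessarily a lattice basis;
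\item weights $\omega_i\ge0$ with $\omega(B)\le2n$, where $\omega(I)=\sum_{i\in I}\omega_i$;
\item an integer $\beta$ with $1\le\beta\le n$.
\end{itemize}
For $u\in\R^\rho$ write $u_i=\ip u{D_i}$ and $\supp u=\{i\in B:u_i\ne0\}$. Call $y\in\R^\rho$ \emph{light} if
\[
\omega(\supp y)\le M\beta\qquad\text{and}\qquad\{y_i\}\le1/M\ \text{ for all }i\in B .
\]
Call a semialgebraic set $G\subseteq[-n,n]^\rho$ \emph{rich} if for every light $y$ there is $u\in G\cap(y+\Z^\rho)$ with
\begin{equation}\label{eq:leak}
\omega(\supp u\setminus\supp y)\le3\beta .
\end{equation}

\begin{proposition}\label{prop:list}
There is an absolute constant $C_0$ with the following property. For every rich $G$ there is a set $\cC\subseteq\Omega$ with $|\cC|\le\exp(C_0\lambda^{12}n/\beta)$, such that $\mu(\cC)\ge1-1/(8\lambda)$ for every probability measure $\mu$ on $\Omega$ satisfying
\begin{equation}\label{eq:mu}
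\mu\{\xi:|\ip u\xi|>2\Theta\}\le24/\Theta\qquad\text{for all }u\in G .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a random element of $G$.}
For light $y$, put $f(y)=y+w$, where $w$ is the first vector in a fixed enumeration of $\Z^\rho$ for which $y+w$ lies in $G$ and satisfies \eqref{eq:leak}. The map $f$ is semialgebraic on bounded semialgebraic sets, so all sets below are measurable.

Let $(r_i)_{i\in B}$ be the basis dual to $(D_i)_{i\in B}$, and put $\Delta=|\det(D_i)_{i\in B}|$. Then $\Delta r_i\in\Z^\rho$. For $I\subseteq B$, let $\mathbf P_I$ be the law of $y=\sum_{i\in I}y_ir_i$, where the $y_i$ are independent and uniform on $\bigcup_{h=0}^{\Delta-1}[h,h+1/M)$. If $\omega(I)\le M\beta$, such a $y$ is light.

Put $p=\beta/(20n)$ and $R=20\lambda^2=M/3$. Form a random subset of $B$ by including each element independently with probability $p$. Let $I_0$ be this subset if its weight is at most $\beta$, and let $I_0=\emptyset$ otherwise. For $\ell=0,\dots,R-1$, draw $y^{(\ell)}$ from $\mathbf P_{I_\ell}$ and put
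\[
I_{\ell+1}=I_\ell\cup\supp f(y^{(\ell)}).
\]
By \eqref{eq:leak} and induction, $\omega(I_\ell)\le(1+3\ell)\beta\le M\beta$ for $\ell<R$, so the process is well defined. Finally choose $\ell\in\{0,\dots,R-1\}$ uniformly and independently. Let $\nu$ be the law of $u=f(y^{(\ell)})$, and define
\[
\cC=\Bigl\{\xi\in\Omega:\ \nu\{u:|\ip u\xi|>2\Theta\}\le\frac1{10\lambda}\Bigr\}.
\]
If $\mu$ satisfies \eqref{eq:mu}, then Fubini's theorem and Markov's inequality give
\[\mu(\Omega\setminus\cC)\le240\lambda/\Theta\le1/(8\lambda).\]
It remains to bound $|\cC|$.

\medskip\noindent
\textbf{Claim.} \emph{If $\cC'\subseteq\cC$ has affine dimension $m\ge40/p$, then it has a subset of size at least $\exp(-O(\lambda^{10}))|\cC'|$ and affine dimension at most $(1-\frac p{10\lambda})m$.}
\medskip

Assume the Claim. After $O(\lambda^2/p)$ applications we reach a subset of affine dimension less than $40/p$. That subset projects injectively onto fewer than $40/p$ coordinates, so it has at most $(2n^2+1)^{40/p}$ points. Hence $|\cC|\le\exp(O(\lambda^{12}/p))$, as required. The remaining steps prove the Claim.

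\emph{Step 2: a round in which the rank grows little.}
Fix $\xi_0\in\cC'$. Let $\mu'$ be the uniform measure on $\cC'-\xi_0$, and let $E$ be the linear span of this set, so $\dim E=m$. Let $W\subset E^*$ be the lattice dual to $E\cap\Z^\rho$. Let $\pi:\R^\rho\to E^*$ be restriction of functionals; then $\pi(\Z^\rho)\subseteq W$. For $I\subseteq B$ put
\[V(I)=\spn\{\pi(r_i):i\in I\},\qquad \rk I=\dim V(I).\]
We show that, with probability at least $\frac12$, the pair $(I,u)=(I_\ell,f(y^{(\ell)}))$ satisfies
\begin{enumerate}
\item[(a)] $\rk I\ge pm/2$;
\item[(b)] $\rk(I\cup\supp u)\le(1+1/\lambda)\rk I$;
\item[(c)] $\mu'\{\xi:|\ip u\xi|>4\Theta\}\le1/\lambda$.
\end{enumerate}

The initial random subset has expected weight at most $\beta/10$, so it is discarded with probability at most $\frac1{10}$. Fix $m$ indices $i$ for which the $\pi(r_i)$ form a basis of $E^*$. By Chebyshev's inequality, fewer than $pm/2$ of them are selected with probability at most $4/(pm)\le\frac1{10}$. So $\rk I_0\ge pm/2$ with probability at least $\frac45$, and this implies (a).

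In that case the ranks $\rk I_\ell$ are nondecreasing and lie between $1$ and $n$. So (b) fails in at most $\log n/\log(1+1/\lambda)\le2\lambda^2=R/10$ of the rounds.

Each $\xi\in\cC'-\xi_0$ satisfies $\nu\{u:|\ip u\xi|>4\Theta\}\le1/(5\lambda)$. So (c) fails with probability at most $\frac15$. The total failure probability is at most $\frac15+\frac1{10}+\frac15=\frac12$.

Conditionally on $I_\ell=I$, the vector $y^{(\ell)}$ has law $\mathbf P_I$. So we can fix a set $I$ satisfying (a) such that $u=f(y)$ satisfies (b) and (c) with $\mathbf P_I$-probability at least $\frac12$. Put $V=V(I)$ and $k=\dim V$.

When (b) holds, $V(I\cup\supp u)$ is spanned by $V$ and at most $k/\lambda$ of the vectors $\pi(r_i)$. There are at most $(\rho+1)^{k/\lambda}\le e^k$ such spaces. Hence there are a space $V'\supseteq V$ with $\dim V'\le k+k/\lambda$, and a bounded semialgebraic set $Y$ of light vectors supported in $I$, such that
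\[
\mathbf P_I(Y)\ge\tfrac12e^{-k}\ge e^{-2k},\qquad U_0:=\pi(f(Y))\subseteq V',
\]
and every $u\in f(Y)$ satisfies (c).

\emph{Step 3: measure in a torus.}
The lattice $V\cap W$ contains $\Delta\pi(r_i)$ for $i\in I$. So $\T=V/(V\cap W)$ is a compact torus of dimension $k$. All Haar measures below have total mass $1$.

Choose $I'\subseteq I$ such that $(\pi(r_i))_{i\in I'}$ is a basis of $V$, and condition on the coordinates $y_i$ with $i\in I\setminus I'$. The law of the remaining coordinates is at most $M^k$ times the uniform law on $[0,\Delta)^{I'}$. That uniform law pushes forward to Haar measure on $\T$, because the vectors $\Delta\pi(r_i)$, $i\in I'$, generate a finite-index sublattice of $V\cap W$. Therefore the image $\overline Y$ of $\pi(Y)$ in $\T$ has Haar measure at least $(e^2M)^{-k}$.

\emph{Step 4: thickening.}
Put $V''=V+\spn U_0\subseteq V'$, and write $\dim V''=k+h$, so $h\le k/\lambda$. Choose $a_1,\dots,a_h\in U_0$ that form a basis of $V''/V$. Write $a_t=c_t+w_t$ with $c_t\in\pi(Y)\subseteq V$ and $w_t\in V''\cap W$. Then $V''\cap W$ is a full lattice in $V''$, and $\T$ is a subtorus of $\T''=V''/(V''\cap W)$. The image of $U_0$ in $\T''$ is $\overline Y$. Put
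\[
U=U_0+\sum_{t=1}^h[0,n^{-5}]\,a_t .
\]
The homomorphism
\[
\T\times(\R/\Z)^h\to\T'',\qquad(v,\theta)\mapsto v+\sum_t\theta_tw_t,
\]
is surjective, so it preserves Haar measure. If $\theta\in[0,n^{-5}]^h$ and $v\in\overline Y+\sum_t\theta_tc_t$, it sends $(v,\theta)$ into the image of $U$. So that image has measure at least $n^{-5h}(e^2M)^{-k}$. Normalize volume on $V''$ so that $V''\cap W$ has covolume $1$. We obtain
\[
\vol U\ge(e^7M)^{-k}\ge(e^7M)^{-(k+h)} .
\]
For $u\in U_0$ and $\xi\in\cC'-\xi_0$ we have $|\ip u\xi|\le2n^3$. Thickening changes these pairings by at most $h\,n^{-5}\cdot2n^3\le1$. So each $u\in U$ satisfies $|\ip u\xi|\le n^4$ on $\cC'-\xi_0$, and by (c),
\[\mu'\{\xi:|\ip u\xi|>4\Theta+1\}\le1/\lambda.\]

\emph{Step 5: conclusion.}
A basis of $V''\cap W$ identifies $V''$ with $\R^{k+h}$. Evaluation on this basis is a surjection $\psi:E\to\R^{k+h}$ that maps $E\cap\Z^\rho$ into $\Z^{k+h}$, and $\ip u\xi=\ip u{\psi(\xi)}$ for $u\in V''$. Apply Lemma~\ref{lem:atom} to $\psi_*\mu'$ and $U$, with $H=4\Theta+1$ and $\alpha=(e^7M)^{-1}$. Here $H/\alpha=O(\lambda^4)$.

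Pulling back by $\psi$, we obtain an affine subspace of $E$ of $\mu'$-measure at least $\exp(-O(\lambda^{10}))$. Its codimension is at least $k/(5\lambda)\ge pm/(10\lambda)$. This proves the Claim.
\end{proof}

\section{The encoding}\label{sec:code}

We now prove Theorem~\ref{thm:count}. A \emph{state} of an admissible tuple consists of the sum $b$, a set $J$ with $\{1,\dots,\rho\}\subseteq J\subseteq\{1,\dots,n\}$, and the vectors $D_j$ for $j\in J$. Let $A$ be the complement of $J$, and suppose that $a=|A|\ge1$. We write $u_j=\ip u{D_j}$ for every $j$.

\subsection*{A basis adapted to a state}
Let $\beta$ be an integer with $1\le\beta\le a$, and put $\varepsilon=\beta/a$. Consider the linear program
\[
\text{minimize }\sum_{j\in J}x_j\quad\text{subject to}\quad x\in\R^J_{\ge0},\quad
\sum_{j\in J}x_jD_j=(1-\varepsilon)b+\varepsilon\sum_{j\in J}D_j .
\]
By (A1) it is feasible, with value at most $(1-\varepsilon)\|b\|_1+\varepsilon|J|\le n$. By a fixed rule, choose a basic optimal solution $x$, supported on a set $B\subseteq J$ that indexes a basis of $\R^\rho$. Put $\omega_i=\max(x_i,1)$ for $i\in B$. The data $B$ and $\omega$ depend only on the state and on $\beta$.

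We have
\begin{equation}\label{eq:b}
\sum_{i\in B}x_iD_i+\varepsilon\sum_{j\in A}D_j=b .
\end{equation}
So (A2) gives $\sum_{i\in B}\min(x_i,1)+\beta\ge\rho=|B|$. Equivalently,
\begin{equation}\label{eq:def}
\sum_{i\in B}(\omega_i-x_i)=\sum_{i\in B}(1-x_i)_+\le\beta .
\end{equation}
In particular $\omega(B)\le2n$. We use the terminology of Section~\ref{sec:list} for these $B$, $\omega$ and $\beta$. Put
\[\sigma=2M\beta,\qquad s=2\Theta\sigma\lambda=O(\lambda^5\beta).\]

\begin{lemma}\label{lem:round}
For every light $y$ there is $u\in(y+\Z^\rho)\cap[-n,n]^\rho$ that satisfies \eqref{eq:leak}, $|\supp u|\le\sigma$ and $\sum_{j\in A}|u_j|\le3a$.
\end{lemma}

\begin{proof}
Take $u$ from (A3). The numbers $u_1,\dots,u_n$ are less than $1$ and have nonnegative sum, so they lie in $[-n,n]$. The first $\rho$ of them are the standard coordinates of $u$.

For $i\in B$ we have $u_i=\{y_i\}-z_i$ with $z_i\in\Z_{\ge0}$. Since $y$ is light, $\sum_{i\in B}x_i\{y_i\}\le\beta$. Pairing \eqref{eq:b} with $u$ gives
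\begin{equation}\label{eq:key}
0\le\ip ub\le\beta-\sum_{i\in B}x_iz_i+\varepsilon\sum_{j\in A}u_j .
\end{equation}
The last term is at most $\beta$, so $\sum_{i\in B}x_iz_i\le2\beta$. By \eqref{eq:def}, the set $\{i\in B:z_i\ge1\}$ has weight at most $3\beta$. It contains $\supp u\setminus\supp y$, which proves \eqref{eq:leak}. Since all $\omega_i\ge1$, we also get $|\supp u|\le(M+3)\beta\le\sigma$.

Finally, \eqref{eq:key} gives $\sum_{j\in A}u_j\ge-a$. Hence
\[\sum_{j\in A}|u_j|=2\sum_{j\in A}(u_j)_+-\sum_{j\in A}u_j\le3a.\qedhere\]
\end{proof}

\subsection*{Samples}
For a finite sequence $S$ of vectors, let $q_S(u)$ be the proportion of its terms $\xi$ with $|\ip u\xi|>\Theta$. For $A'\subseteq A$, write $q_{A'}$ when the sequence is $(D_j)_{j\in A'}$. Define the semialgebraic set
\[
G(S)=\{u\in[-n,n]^\rho:\ |\supp u|\le\sigma,\ q_S(u)\le12/\Theta\}.
\]
It depends only on the state, on $\beta$ and on $S$.

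\begin{lemma}\label{lem:sample}
Let $A'\subseteq A$ with $|A'|\ge a/2$. There is a sequence $S$ of $s$ vectors from $\{D_j:j\in A'\}$, with repetitions allowed, such that $G(S)$ is rich and $q_{A'}(u)\le24/\Theta$ for all $u\in G(S)$.
\end{lemma}

\begin{proof}
We use the sampling argument of Vapnik and Chervonenkis \cite{VC}. An arrangement of at most $2n$ affine hyperplanes in a space of dimension at most $\sigma$ has at most $\sum_{i\le\sigma}2^i\binom{2n}i\le(4n+1)^\sigma$ faces. The vectors $u$ with $|\supp u|\le\sigma$ lie in a union of at most $n^\sigma$ such spaces. So they give at most $n^{3\sigma}$ different sets $\{j\in A':|u_j|>\Theta\}$.

Draw $s$ indices from $A'$ independently and uniformly, and apply the Chernoff bounds. A set of density at most $6/\Theta$ receives more than $12s/\Theta$ draws with probability at most $e^{-2s/\Theta}$. A set of density greater than $24/\Theta$ receives at most $12s/\Theta$ draws with probability at most $e^{-3s/\Theta}$. Since $n^{3\sigma}e^{-2s/\Theta}=n^{3\sigma}e^{-4\sigma\lambda}<1$, there is a sample $S$ such that, whenever $|\supp u|\le\sigma$,
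\[
q_{A'}(u)\le6/\Theta\ \Longrightarrow\ q_S(u)\le12/\Theta\ \Longrightarrow\ q_{A'}(u)\le24/\Theta .
\]
Each vector $u$ from Lemma~\ref{lem:round} has $q_{A'}(u)\le3a/(\Theta|A'|)\le6/\Theta$, and so lies in $G(S)$. Thus $G(S)$ is rich.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix a state with $a\ge1$, and put $r=\lfloor\log_2a\rfloor\le2\lambda$. For any admissible tuple with this state, we construct sets $A=A_0\supseteq\dots\supseteq A_r$ and lists $\cC_0,\dots,\cC_r\subseteq\Omega$ such that
\begin{equation}\label{eq:ind}
D_j\in\cC_\ell\ \text{ for }j\in A_\ell,\qquad
|A_\ell|\ge\Bigl(1-\frac\ell{4\lambda}\Bigr)a\ge\frac a2,\qquad
\log|\cC_\ell|=O(\lambda^{12}n/2^\ell).
\end{equation}
Start with $\cC_0=\Omega$, for which $\log|\cC_0|=O(n\lambda)$.

For $1\le\ell\le r$, apply Lemma~\ref{lem:sample} with $\beta=2^\ell$ and $A'=A_{\ell-1}$. This gives a sequence $S_\ell$ of $O(\lambda^52^\ell)$ elements of $\cC_{\ell-1}$. Let $\cC_\ell$ be the list that Proposition~\ref{prop:list} attaches to $G(S_\ell)$, and put $A_\ell=\{j\in A_{\ell-1}:D_j\in\cC_\ell\}$. The law of $D_j$, for $j$ uniform in $A_{\ell-1}$, satisfies \eqref{eq:mu}. So at most a proportion $1/(4\lambda)$ of $A_{\ell-1}$ is lost, and \eqref{eq:ind} holds.

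The list $\cC_\ell$ is determined by the state, by $\ell$ and by $S_\ell$. So, given the state and $S_1,\dots,S_{\ell-1}$, the logarithm of the number of possible $S_\ell$ is at most
\[
O(\lambda^52^\ell)\cdot O(\lambda^{12}n/2^{\ell-1})=O(n\lambda^{17}).
\]
Given $S_1,\dots,S_r$, there are at most $2^n|\cC_r|^a=\exp(O(n\lambda^{12}))$ possibilities for the set $A_r$ and the vectors $(D_j)_{j\in A_r}$. Here we used $a<2^{r+1}$.

Now pass to the state with index set $J\cup A_r$. We have shown that each state has at most $\exp(O(n\lambda^{18}))$ successors, and that each step at least halves the number of unknown vectors. There are at most $(n+1)^n$ initial states with $J=\{1,\dots,\rho\}$, one for each $b$. After at most $1+\log_2n$ steps the whole tuple is known. So there are at most $\exp(O(n\lambda^{19}))$ admissible tuples.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}. The finitely many small values of $d$ are absorbed into $C$.

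\section{The algorithm}\label{sec:alg}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For bounded $d$, use exhaustive search as in Remark~\ref{rem:old}. Otherwise, for each $n$ with $d<n\le3d$ and $\rho=n-d$, we traverse the tree of all the choices counted in the proof of Theorem~\ref{thm:count}. The bases $B$ are found by linear programming. The only step that needs attention is computing the lists. We replace them by slightly larger lists that are easy to compute.

Suppose that a candidate state, a value $\beta$ and a sequence $S$ are given. Discard the branch if $S$ has more than $n$ distinct terms. Otherwise $G(S)$ is a union of at most $4^n$ explicit rational polytopes. Each is obtained by choosing a set that contains the support, and the terms of $S$ on which $|\ip u\xi|\le\Theta$ is imposed. So in time $\exp(O(n\lambda))$ we can compute the set $G'$ of points of $n^{-2}\Z^\rho$ within sup-distance $n^{-2}$ of $G(S)$.

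Let $\mathcal P$ be the polytope of probability measures $\mu$ on $\Omega$ with
\[
\mu\{\xi:|\ip{u'}\xi|>\Theta+1\}\le24/\Theta\qquad\text{for all }u'\in G'.
\]
It has a description of size $\exp(O(n\lambda))$. We may take $C_0$ to be an integer. Put $K=3^{\lceil C_0\lambda^{12}n/\beta\rceil}$ and start with $\cC^\sharp=\emptyset$. As long as linear programming finds some $\mu\in\mathcal P$ with $\mu(\Omega\setminus\cC^\sharp)>1/(4\lambda)$, add to $\cC^\sharp$ all $\xi$ with $\mu(\xi)\ge1/(8\lambda K)$. Discard the branch if more than $K$ iterations are needed. The procedure takes time $\exp(O(n\lambda^{12}))$, and its output satisfies $|\cC^\sharp|\le8\lambda K^2$.

Now suppose that the state comes from an admissible tuple, and that $S$ is the sample given by Lemma~\ref{lem:sample} for $A'$. Moving $u$ by $n^{-2}$ in the sup norm changes $\ip u\xi$ by at most $1$ for $\xi\in\Omega$. Therefore the law of $D_j$, for $j$ uniform in $A'$, lies in $\mathcal P$. For the same reason, every $\mu\in\mathcal P$ satisfies \eqref{eq:mu}.

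Let $\cC$ be the list from Proposition~\ref{prop:list}, so $|\cC|\le K$. Each measure $\mu$ used in the loop has $\mu(\cC\setminus\cC^\sharp)>1/(8\lambda)$. So each iteration adds a new element of $\cC$, and the branch is not discarded. When the loop ends, $D_j\in\cC^\sharp$ for all but a proportion at most $1/(4\lambda)$ of the indices $j\in A'$. Hence \eqref{eq:ind} holds with the lists $\cC^\sharp$ in place of $\cC$.

The resulting tree has $\exp(O(n\lambda^{19}))$ nodes, and every admissible tuple occurs at a leaf. At each leaf, form $v_1,\dots,v_n$ from \eqref{eq:gale}, taking $v_{\rho+1},\dots,v_n$ to be the standard basis. Test whether they are the vertices of a smooth Fano polytope by examining all $d$-element subsets. If they are, consider all orderings of the vertices that begin with the vertices of a facet. Write the vertex matrix in the basis given by that facet, and keep the lexicographically least result. This normal form takes time $\exp(O(n\lambda))$ to compute. Sorting the normal forms removes duplicates. By Lemma~\ref{lem:adm} and Theorem~\ref{thm:cas}, the list is complete.
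\end{proof}

\begin{remark}
Letwin, Reis and Rothvoss \cite{LRR} recently obtained Theorem~\ref{thm:RM} with $t=O(\sqrt{\log (2k)})$. Using their result in Lemma~\ref{lem:atom} lowers the exponent $19$ to $18$. Whether $\log N(d)=(1+o(1))\,d\log d$ remains open.
\end{remark}

\end{document}
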